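\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bI}{\mathbb{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\si}{\sigma}
\newcommand{\Si}{\Sigma}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\btau}{{\boldsymbol\tau}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\Boxs}{\mathrm{Box}(\si)}
\newcommand{\Asym}{\mathrm{Asym}}
\newcommand{\lmax}{\lambda_{\max}}
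\newcommand{\llangle}{\Big\langle\!\!\Big\langle}
\newcommand{\rrangle}{\Big\rangle\!\!\Big\rangle}
\DeclareMathOperator*{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem*{Theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}
\title[Central charges of T-dual branes in all genera]{Central charges of T-dual branes for projective toric orbifolds in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the equivariant descendant Gromov-Witten potentials of a projective toric orbifold, in any genus and with Gamma-type classes of coherent sheaves inserted, are equal to oscillatory integrals over products of T-dual branes. No positivity is assumed. The integrands are built from the primitive form, which we show to be Borel summable, and from an Eynard-Orantin recursion on the Landau-Ginzburg mirror. For a semi-positive orbifold, in genus zero with one insertion, this is a theorem of Fang.
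\end{abstract}
\maketitle

\section{Introduction}

The mirror of an $n$-dimensional projective toric orbifold $\cX$ is a Laurent polynomial $W$ on $(\bC^*)^n$. On the universal cover, $W$ has an equivariant perturbation $\tW$, and T-duality attaches a cycle $\Xi(\cE)$ to each equivariant coherent sheaf $\cE$. For semi-positive $\cX$, Fang \cite{Fa} proved that
\begin{equation}\label{eqn:fang}
\llangle\frac{\kappa_z(\cE)}{z(z+\psi)}\rrangle_{0,1}^{\cX}=\int_{\Xi(\cE)}e^{-\tW/z}\,\Omega,\qquad \Omega=\frac{dY_1}{Y_1}\cdots\frac{dY_n}{Y_n}.
\end{equation}
The class $\kappa_z(\cE)$ is the product of a Gamma class and a Chern character, and the descendant potential is evaluated at the mirror map. We extend \eqref{eqn:fang} to every projective toric orbifold, every genus, and any number of sheaves.

\subsection{Motivation}
\subsubsection{Positivity}
Formula \eqref{eqn:fang} refines Iritani's identification of the Gamma-integral structure with the lattice of integration cycles \cite{Ir09}. Fang-Zhou \cite{FZ} applied it to the Gamma II conjecture, and Aleshkin-Fang-Wang \cite{AFW} gave another proof in the Fano case. All of these works need semi-positivity. Without it the $I$-function diverges, $\Omega$ ceases to be the primitive form, and $W$ has too many critical points.

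Coates-Corti-Iritani-Tseng \cite{CCIT2}, building on \cite{Ir07,CCIT1}, proved a mirror theorem with no positivity assumption. Their isomorphism is a formal power series in $z$, and they leave its integral structure open. Iritani \cite{Ir20} lifts formal decompositions of non-equivariant quantum connections to sectors by the Hukuhara-Turrittin theorem, and compares them with $K$-theory in the semi-positive case. For fixed non-zero equivariant parameters there is no differential equation in $z$ to which that theorem could be applied. We obtain the sectorial lift from direct estimates of the integrals.

\subsubsection{Higher genus}
For $\bP^1$, Fang-Liu-Zong \cite{FLZ} expressed all descendant potentials as oscillatory integrals of Eynard-Orantin invariants \cite{EO}. Orbifold lines are studied in \cite{Ta,La}, and toric Calabi-Yau $3$-orbifolds in \cite{FLYZ}. In these works the recursion lives on a curve. Zong \cite{Zo} proposed extending it to mirrors of higher dimension. We do this by realizing the local recursion of \cite{DOSS,Mi} by $n$-forms on the complement of the critical points of $\tW$. These forms can be integrated over T-dual branes.

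\subsection{Main theorem}
Let $W=\sum_ja_jY^{b_j}$ with $a_j>0$. The exponents are the generators of the rays of the stacky fan, together with any finite set of further vectors. Let $\lambda$ be the equivariant parameter. The primitive form $\zeta$ (Definition \ref{def:flat}) and the forms $\omega_{g,m}$ (Definition \ref{def:recursion}) are constructed from the mirror alone. In general their coefficients are formal power series in $z$ and in $z_1,\dots,z_m$ respectively.

\begin{Theorem*}
Let $\cX$ be a projective toric orbifold and let $\lmax>0$. Suppose that $W$ is tame and close to the large radius limit (Assumption \ref{ass:main}). For $|\lambda|\le\lmax$, the forms $\zeta$ and $\omega_{g,m}$ are Borel summable in the direction in which the branes go to infinity. Under the mirror map, their sums satisfy
\begin{align}
\label{eqn:main-zero}
\llangle\frac{\kappa_z(\cE)}{z(z+\psi)}\rrangle_{0,1}^{\cX}&=\int_{\Xi(\cE)}e^{-\tW/z}\,\zeta,\\
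\label{eqn:main}
\llangle\frac{\kappa_{z_1}(\cE_1)}{z_1+\psi_1},\dots,\frac{\kappa_{z_m}(\cE_m)}{z_m+\psi_m}\rrangle_{g,m}^{\cX}
&=\int_{\Xi(\cE_1)}\!\cdots\!\int_{\Xi(\cE_m)}e^{-\sum_i\tW(y_i)/z_i}\,\omega_{g,m}
\end{align}
for all $\cE,\cE_i\in D^b\mathrm{Coh}_\bT(\cX)$, all $g\ge0$ and $m\ge1$ with $2g-2+m>0$, and all sufficiently small $z,z_i>0$.

In the semi-positive case the assumption holds for all small K\"ahler parameters $q$, and no summation is needed. Then $\zeta=\Omega$, the forms $\omega_{g,m}$ can be taken independent of the $z_i$, and both identities hold for all $z,z_i>0$.
\end{Theorem*}

\begin{remark}
The identities are exact, and they include the non-equivariant case $\lambda=0$. The further vectors are unrestricted, so the mirror map can be made to vary in every direction of the big quantum cohomology.
\end{remark}

\begin{remark}
Outside the semi-positive case, both the Borel sums and the ends of the branes depend on a direction that avoids the extra critical values of $W$. The theorem shows that the integrals do not. Tameness holds for generic coefficients $a_j$, and we do not treat the remaining ones.
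\end{remark}

\subsection{Outline}
Section \ref{sec:toric} fixes notation, and Section \ref{sec:mirror} constructs the branes. In Section \ref{sec:oscillatory} we compute the integrals over truncated branes up to an exponentially small error. The estimate holds on a sector of opening greater than $\pi$, and this forces \eqref{eqn:main-zero}. Section \ref{sec:recursion} defines the recursion and proves \eqref{eqn:main}. The Gromov-Witten input consists of the formal mirror theorem of \cite{CCIT1,CCIT2} and Givental's formula \cite{Gi,Te,Zo}.

\section{Projective toric orbifolds}\label{sec:toric}

\subsection{Definition}
Let $N\cong\bZ^n$, $M=\mathrm{Hom}(N,\bZ)$ and $\bT=N\otimes\bC^*$. The orbifold $\cX$ is given by a projective simplicial fan $\Si$ in $N_\bR$ and by vectors $b_1,\dots,b_{r'}\in N$ generating its rays \cite{BCS}. We regard a cone as a subset of $\{1,\dots,r'\}$. The letter $\si$ always denotes a maximal cone, and $\fp_\si=BG_\si$ is its fixed point. We also fix a possibly empty list of further vectors $b_{r'+1},\dots,b_r\in N$, with all $b_j$ distinct.

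Write $v\in N_\bR$ as $\sum v_ib_i$ in the smallest cone that contains it. Put $v_j=0$ for all other $j\le r$, and $|v|=\sum v_j$. Let $\Boxs$ be the set of $\nu\in N$ in the cone $\si$ with all $\nu_i<1$.

\subsection{Chen-Ruan cohomology}
The ring $H=H^*_{\mathrm{CR},\bT}(\cX;\bC)$ is free over the ring $\bC[\lambda]$ of polynomials in $\lambda\in N_\bC$. Let $\mu$ be its rank. By \cite[Section 2.3]{CCIT2}, it has a $\bC$-basis $\one_k$, $k\in N$, with $\one_k$ of complex degree $|k|$. The product $\one_k\one_l$ is $\one_{k+l}$ if $k$ and $l$ lie in a common cone, and is zero otherwise. The toric divisors $\mathcal D_i$ have classes $\bar D_i=\one_{b_i}$. We put $\bar D_j=0$ for $j>r'$, so that
\[
\langle\chi,\lambda\rangle=\sum_j\langle\chi,b_j\rangle\bar D_j,\qquad\chi\in M.
\]

Fix a $\bC[\lambda]$-basis $e_s=\one_{k^s}$, $1\le s\le\mu$, with $k^1=0$. Then $|k^s|\le n$. Norms of vectors and matrices refer to this basis. Let $e^s$ be the dual basis for the orbifold Poincar\'e pairing $(\ ,\ )$.

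We write the restriction of $\gamma\in H$ to $\fp_\si$ as $\gamma|_\si=\sum_{\nu\in\Boxs}\gamma_{\si,\nu}\one_\nu$. The tangent weights $\lambda_{\si,i}=\bar D_i|_\si$ are determined by $\lambda=\sum_{i\in\si}\lambda_{\si,i}b_i$.

\subsection{Line bundles and Gamma classes}
The group $K_\bT(\cX)$ is generated by the line bundles $\cL_l=\cO(\sum l_i\mathcal D_i)$. The class $\kappa_z(\cE)=\widetilde\Gamma_z(T\cX)\widetilde{\mathrm{ch}}_z(\cE)$ of \cite{Fa} is additive in $\cE$. By localization it is given by
\begin{equation}\label{eqn:kappa}
(\kappa_z(\cL_l),\gamma)=\sum_\si\sum_{\nu\in\Boxs}\frac{\gamma_{\si,\nu}}{|G_\si|}\prod_{i\in\si}z^{c_i}\Gamma(c_i)e^{-2\pi\ii l_ic_i},\qquad c_i=\frac{\lambda_{\si,i}}z+\nu_i,
\end{equation}
which may be taken as its definition. Here $z$ lies on the universal cover of $\bC^*$.

For $\chi\in M$ let $[\chi]$ be the line bundle with $l_i=-\langle\chi,b_i\rangle$. We call an additive function $P$ on $K_\bT(\cX)$ \emph{equivariant} if
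\[
P([\chi]\cE)=e^{2\pi\ii\langle\chi,\lambda\rangle/z}P(\cE).
\]
For example, $\kappa_z$ is equivariant. Let $\chi_\bT(\cE,\cF)\in\bZ[M]$ be the equivariant Euler pairing. The next lemma is standard; for (c) compare \cite{Ir09,CIJ}.

\begin{lemma}\label{lem:K}
\begin{enumerate}
\item[(a)] Some product $\prod_s(1-[\chi_s])$, with all $\chi_s\ne0$, maps $K_\bT(\cX)$ into the span of the classes $\cO_{\fp_\si}\otimes\cL_l$.
\item[(b)] There are finitely many classes $\cF_s,\cF_s'$ such that $\cE=\sum_s\chi_\bT(\cF_s,\cE)\cF'_s$ for all $\cE$.
\item[(c)] We have $(\kappa_{e^{\pi\ii}z}(\cF),\kappa_z(\cE))=(2\pi\ii z)^n\chi_\bT(\cF,\cE)$, where $[\chi]$ is evaluated as $e^{2\pi\ii\langle\chi,\lambda\rangle/z}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) If $\chi\perp\tau$, then $1-[\chi]$ annihilates the $K$-group of the orbit of the cone $\tau$. Take one factor for each non-maximal cone and use the localization sequence.

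(b) The stack $[\cX\times\cX/\bT]$ is the quotient of an open subset of $\bC^{r'}\times\bC^{r'}$ by a closed subgroup of the coordinate torus. Its $K$-group is therefore generated by the $\cL_l\boxtimes\cL_{l'}$. Expand the class of the diagonal in these generators.

(c) The reflection formula gives
\[
z^c\Gamma(c)\cdot(e^{\pi\ii}z)^{1-c}\Gamma(1-c)=\frac{2\pi\ii z}{1-e^{2\pi\ii c}}.
\]
For $\cF=\cL_{l'}$ and $\cE=\cL_l$, the pairing is thus $(2\pi\ii z)^n$ times
\[
\sum_{\si,\nu}\frac1{|G_\si|}\prod_{i\in\si}\frac{e^{-2\pi\ii(l_i-l_i')c_i}}{1-e^{2\pi\ii c_i}}.
\]
This is the fixed point formula for $\chi_\bT(\cF,\cE)$.
\end{proof}

\subsection{Gromov-Witten potentials}
For $\btau\in H$, let
\[
\llangle\gamma_1\psi_1^{k_1},\dots,\gamma_m\psi_m^{k_m}\rrangle^\cX_{g,m}=\sum_{d,l}\frac1{l!}\langle\gamma_1\psi_1^{k_1},\dots,\gamma_m\psi_m^{k_m},\btau,\dots,\btau\rangle^\cX_{g,m+l,d}
\]
be the generating function of equivariant descendant invariants. By the divisor equation, the divisor part of $\btau$ replaces the Novikov variables. Invariants with insertions $1/(z_i+\psi_i)$ are rational functions of $\lambda$ and the $z_i$, by virtual localization. Define $S(z)$ by
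\[
(S(z)\gamma,\gamma')=(\gamma,\gamma')-\llangle\gamma,\frac{\gamma'}{z+\psi}\rrangle^\cX_{0,2},
\]
and put $Z(\cE,z)=S(z)^*\kappa_z(\cE)$. With the usual unstable terms, the left side of \eqref{eqn:main-zero} is $(Z(\cE,z),\one_0)$.

We use three standard facts \cite{Gi,Zo}. The first two are $S(-z)^*S(z)=1$ and $-z\partial_\gamma S=S\circ(\gamma\star_\btau)$, where $\star_\btau$ is the quantum product. The third is that for $2g-2+m>0$,
\begin{equation}\label{eqn:ancestor}
\llangle\frac{\gamma_1}{z_1+\psi_1},\dots,\frac{\gamma_m}{z_m+\psi_m}\rrangle^\cX_{g,m}=\llangle\frac{S(z_1)^*\gamma_1}{z_1+\bar\psi_1},\dots,\frac{S(z_m)^*\gamma_m}{z_m+\bar\psi_m}\rrangle^\cX_{g,m}.
\end{equation}
The ancestor classes $\bar\psi_i$ are pulled back from $\overline{\mathcal M}_{g,m}$, so they are nilpotent.

\section{The mirror and its T-dual branes}\label{sec:mirror}

\subsection{The Landau-Ginzburg model}
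Let $\cY=M_\bC/2\pi\ii M$, and put $Y^k=e^{\langle y,k\rangle}$ for $y\in M_\bC$ and $k\in N$. A basis of $M$ gives the form $\Omega$ and a flat metric on $\cY$. For $a\in\bR_{>0}^r$ define
\[
x_j=\log a_j+\langle y,b_j\rangle,\qquad X_j=e^{x_j},\qquad W=\sum_{j=1}^rX_j,\qquad\tW=W-\langle y,\lambda\rangle.
\]
The superpotential $W+\sum w_jx_j$ of \cite{Fa} is the case $\lambda=-\sum w_jb_j$, up to a constant that shifts $\btau$ by a multiple of the unit.

Put $w_k=\prod_iX_i^{k_i}$ for $k\in N$; this is a positive multiple of $Y^k$. Let $\bK\subset\bQ^r$ be the monoid of extended effective classes, generated by the monoid $\boldsymbol\Lambda_+$ of \cite[Section 2.5]{CCIT2} and by the exponents of the monomials $X_j/w_{b_j}$ in $a$. It is finitely generated and spans a strictly convex cone. Write $q^d=\prod a_j^{d_j}$ for $d\in\bK$. Then:
\begin{itemize}
\item $w_kw_l=q^dw_{k+l}$, where $d\in\bK$ is zero exactly when $k$ and $l$ lie in a common cone;
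\item $X_j=q^dw_{b_j}$, where $d\in\bK$ is zero exactly when $j\le r'$;
\item if $j\notin\si$ and $b_j=\sum_{i\in\si}s_{ij}b_i$, then for some $d\in\bK\setminus0$,
\begin{equation}\label{eqn:chart}
X_j=q^d\prod_{i\in\si}X_i^{s_{ij}},\qquad\sum_{i\in\si}s_{ij}=1-\sum_{j'=1}^rd_{j'}.
\end{equation}
\end{itemize}

Choose $h\in\bZ^r$ such that $|d|=\sum h_jd_j$ is a positive integer on $\bK\setminus0$. We call $|d|$ the \emph{order} of $q^d$. Put
\[
|q|=\max_{d\ne0}(q^d)^{1/|d|},\qquad\ell=1+\max_j|\log a_j|.
\]
Let $\beta\ge0$ be the least number such that $\sum_jd_j\ge-\beta|d|$ on $\bK$. The \emph{semi-positive case} is the case $\beta=0$. It means that $-K_\cX$ is nef and that all $|b_j|\le1$, and it includes the setting of \cite{Fa}.

We fix $\lmax$, and choose in turn a small $\eta>0$, a large $C_0$ and a small $\epsilon_0>0$. A number $R$ is \emph{admissible} if
\[
R\ge C_0\ell,\qquad|q|R^\beta\le\epsilon_0.
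\]
The letters $c,C$ denote positive constants. They may depend on $\eta$, on $\lmax$ and on the sheaves and classes at hand, but not on $a$, $R$, $z$, $\lambda$, $C_0$ or $\epsilon_0$.

We say that $W$ is \emph{tame} if $|dW|/\max_j|X_j|$ is bounded below by a positive number outside a compact subset of $\cY$. This is Kouchnirenko's non-degeneracy condition, which holds for generic $a$. It implies that $\tW$ has finitely many critical points in $\cY$.

\begin{assumption}\label{ass:main}
The function $W$ is tame, and an admissible $R$ exists.
\end{assumption}

The substitution $a_j\mapsto t^{h_j}a_j$ multiplies $|q|$ by $t$ and changes $\ell$ by $O(|\log t|)$. So admissible numbers exist as $t\to0$.

In the semi-positive case the assumption just says $|q|\le\epsilon_0$. To see tameness, suppose that $s=\max|X_j|\ge1$. If $J\subset\{1,\dots,r\}$ is not a cone, then $\prod_{j\in J}X_j=q^dw_k$ with $d\ne0$ and $|k|\le\#J$. Hence $\prod_{j\in J}|X_j/s|\le|q|$. The indices with $|X_j|>|q|^{1/r}s$ therefore form a cone. Their $b_j$ are linearly independent, so $|dW|\ge cs$.

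\subsection{Characteristic cycles}
The coherent-constructible correspondence \cite{FLTZ2} sends $\cE\in D^b\mathrm{Coh}_\bT(\cX)$ to a compactly supported constructible sheaf on $M_\bR$. After a change of sign in the cotangent fibers, its characteristic cycle $\CC(\cE)$ is supported on
\[
\Lambda_\Si=\{(v,u)\in N_\bR\times M_\bR:\ \langle u,b_i\rangle\in\bZ\text{ whenever }v_i>0\}.
\]
For a $\bQ$-ample line bundle $\cL_l$ it is $\sum_\tau\tau\times\Delta_\tau$, where $\Delta_\tau$ is the face of the polytope $\{\langle u,b_i\rangle\ge-l_i\}$ dual to $\tau$. This is the conical limit of the SYZ T-dual brane \cite{FLTZ1,Fa}. Maximal cones carry the orientation dual to the one that $\Omega$ defines on $M_\bR$.

The cycle $\CC(\cE)$ is additive in $\cE$, and tensoring with $[\chi]$ translates $u$ by $\chi$. The correspondence sends the restriction of $\cL_l$ to the chart of $\si$ to the costandard sheaf on $\{\langle u,b_i\rangle>-l_i,\ i\in\si\}$. By the Koszul resolution, $\CC(\cO_{\fp_\si}\otimes\cL_l)$ is therefore the product over $i\in\si$ of the Hankel contours
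\begin{equation}\label{eqn:hankel}
(\infty,1-l_i)\to(0,1-l_i)\to(0,-l_i)\to(\infty,-l_i)
\end{equation}
in the planes with coordinates $(v_i,\langle u,b_i\rangle)$.

\subsection{Truncated branes}
In \cite{Fa}, the set $\Lambda_\Si$ is placed in $M_\bC$ by a linear identification of $N_\bR$ with $M_\bR$. We use a map adapted to $W$, so that the dominant monomials have a prescribed argument. This idea comes from Abouzaid \cite{Ab} and Hanlon \cite{Ha}; see also \cite{FZ}.

Let $K$ be large in terms of $\eta$. For each cone $\tau$, including $0$, choose a maximal cone $\si(\tau)\supset\tau$. For $s\in\bC$ define $y_\tau(s)\in M_\bC$ by
\[
x_i=s\quad(i\in\tau),\qquad x_i=s-K\quad(i\in\si(\tau)\setminus\tau).
\]
Let $\bar b_\tau$ be the average of the $b_i$ with $i\in\tau$, and $\bar b_0=0$. Given $v\in N_\bR$, put $s=\max(1,|v|)$. In a unique way, $v/s=\sum t_\tau\bar b_\tau$ is a convex combination with positive weights over a flag of cones. For $|\phi|\le2\pi$ put
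\[
\iota_\phi(v,u)=\sum t_\tau\,y_\tau(s+\ii\phi)+2\pi\ii u.
\]
This map is piecewise smooth with Lipschitz constant at most $C\ell$, and $|\iota_\phi(v,0)|\le C(\ell+|v|)$. For admissible $R$, the \emph{truncated brane} $\Xi^R_\phi(\cE)$ is the image under $\iota_\phi$ of the part $|v|\le\log R$ of $\CC(\cE)$.

\begin{lemma}\label{lem:brane}
Let $(v,u)\in\Lambda_\Si$ with $|v|\le\log R$, and put $\varrho=e^{\max(1,|v|)}$. At the point $\iota_\phi(v,u)$:
\begin{enumerate}
\item[(i)] $|X_j|\le\varrho$ for all $j$, and $|X_j|\le\eta\varrho$ if $v_j=0$;
\item[(ii)] every $e^{-\ii\phi}X_j$ lies within $\eta\varrho$ of $\bR_{\ge0}$;
\item[(iii)] if $|v|\ge1$, then $e^{-\ii\phi}X_i=\varrho$ for some $i$ with $v_i>0$.
\end{enumerate}
In particular, if $|v|\ge1$, then $\Re(e^{-\ii\phi}W)\ge\varrho/2$ and $|\arg(e^{-\ii\phi}W)|\le2r\eta$. If moreover $v\in\si$, the same holds for $\sum_{i\in\si}X_i$.
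\end{lemma}
\begin{proof}
For $j\notin\si(\tau)$, equation \eqref{eqn:chart} gives $|X_j|\le e^{CK}\varrho\,(|q|\varrho^\beta)^{|d|}$ at $y_\tau(s+\ii\phi)$. If $\epsilon_0$ is small, then $\Re x_j\le s-K$ there for all $j\notin\tau$. Also $\Im x_j$ is bounded there, independently of $K$.

Fix $j$, and let $t$ be the sum of the weights $t_\tau$ with $j\notin\tau$. At $\iota_\phi(v,u)$ we get
\[
\Re x_j\le s-Kt,\qquad\Im x_j=2\pi\langle u,b_j\rangle+\phi+O(t).
\]
If $v_j=0$ then $t=1$, and otherwise $\langle u,b_j\rangle\in\bZ$. Since $te^{-Kt}\le1/K$, this proves (i) and (ii). For (iii), take $i$ in the smallest cone of the flag.
\end{proof}

\subsection{Complete branes}
If $\beta>0$, Lemma \ref{lem:brane} fails for large $|v|$, and we continue the branes by parallel transport. We need the following uniform bound, which is in the spirit of the quantitative Sard theorems of \cite{Yo,KOS}.

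\begin{lemma}\label{lem:sard}
There is an integer $C_1\ge1$, depending only on the $b_j$, such that for all $a\in\bC^r$ and $L>0$ the set $W(\{|dW|\le L\})$ is covered by $C_1$ discs of radius $C_1L$.
\end{lemma}
\begin{proof}
By scaling we may take $L=1$. The sets $J_a=\Re W(\{|dW|\le1\})\subset\bR$ form a semialgebraic family, so each is a union of boundedly many intervals. It suffices to bound their lengths, since replacing $a$ by $\ii a$ treats $\Im W$.

Suppose the lengths are unbounded. For each $t\ge1$ we can then choose $a(t)$, an interval $J(t)\subset J_{a(t)}$ of length $t$, and points $Y(t,x)\in(\bC^*)^n$ for $x\in J(t)$, at which $|dW|\le1$ and $\Re W=x$. These choices can be made semialgebraically.

By cell decomposition there is a compact subinterval $J'(t)$ of length at least $ct$, semialgebraic in $t$, on which $Y(t,\cdot)$ is $C^1$ and all the functions $|Y_s|$, $\Re Y_s/|Y_s|$ and $\Im Y_s/|Y_s|$ are monotone. The maximum of $|Y_s|^{\pm1}$ on $J'(t)$ is semialgebraic in $t$, so it is $O(t^C)$. The path therefore has length $O(\log t)$ in the flat metric. But $|dW|\le1$ on it, and $\Re W$ changes by at least $ct$. This is a contradiction.
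\end{proof}

Put $\varepsilon=1/(100C_1)$ and $L=2\lmax/\sin\varepsilon$, and require $2r\eta\le\varepsilon$. Fix an admissible $R$ and a direction $\theta\in[-\frac14,\frac14]$ such that $|dW|>L$ on the preimage of the sector
\[
\{w\in\bC:\ |w|\ge R/2,\ |\arg w-\theta|\le4\varepsilon\}.
\]
Such directions exist, because for large $C_0$ each disc of Lemma \ref{lem:sard} excludes an interval of length at most $9\varepsilon$.

Let $|\phi-\theta|\le3\varepsilon$. By Lemma \ref{lem:brane}, $W$ maps the boundary of $\Xi_\phi^R(\cE)$ into this sector. Flow the boundary to infinity along the lift of the radial vector field that is orthogonal to the fibers of $W$. The resulting \emph{tail} completes $\Xi^R_\phi(\cE)$ to a cycle $\Xi_\phi(\cE)$. Along the flow, $\arg W$ is constant and $|dy|\le d|W|/L$. So on the tail, for $|\lambda|\le\lmax$,
\begin{equation}\label{eqn:tail}
|\arg W-\phi|\le\varepsilon,\qquad|\langle y,\lambda\rangle|\le C(\ell+\log R)+\tfrac12|W|\sin\varepsilon.
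\end{equation}
By tameness, the lifted field and its derivative are bounded. The volume of the tail, and any Laurent polynomial on it, thus grow at most polynomially in $|W|$.

\begin{definition}
The \emph{T-dual brane} $\Xi(\cE)$ is $\iota_0(\CC(\cE))$ in the semi-positive case, and $\Xi_\theta(\cE)$ otherwise.
\end{definition}

\section{Oscillatory integrals and flat forms}\label{sec:oscillatory}

\subsection{The $I$-function}
Put $p=\sum_j\bar D_j\log a_j$. For a Laurent polynomial $f$, define $I(f)=e^{-p/z}\hat I(f)$ by linearity from
\begin{equation}\label{eqn:I}
\hat I(Y^k)=\sum_d\Bigg(\prod_{j=1}^ra_j^{d_j}\frac{\prod_{s\le0,\,s\in d_j+\bZ}(\bar D_j-sz)}{\prod_{s\le d_j,\,s\in d_j+\bZ}(\bar D_j-sz)}\Bigg)\one_{\sum_j\{-d_j\}b_j}.
\end{equation}
The sum is over those $d\in\bQ^r$ with $\sum d_jb_j=-k$ for which $\{j:d_j\notin\bZ_{\ge0}\}$ is a cone. Thus $I(1)$ is the usual $I$-function at $-z$.

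Let $\delta=\sum h_ja_j\partial/\partial a_j$, taken at fixed $y$, so that $\delta q^d=|d|q^d$. Comparing terms gives $-za_j\partial_{a_j}I(Y^k)=I(X_jY^k)$, and hence
\begin{equation}\label{eqn:relations}
-z\delta I(f)=I(f\,\delta W-z\delta f),\qquad I(f\,\partial_\chi\tW-z\partial_\chi f)=0\quad(\chi\in M).
\end{equation}

The restriction of \eqref{eqn:I} to a fixed point has a simple description. Put $U_\si=\sum_{j\notin\si}X_j$, and expand $fe^{-U_\si/z}$ by \eqref{eqn:chart}. Then $\hat I(f)|_\si$ is obtained by the substitution
\begin{equation}\label{eqn:local}
\prod_{i\in\si}X_i^{\nu_i+n_i}\longmapsto\prod_{i\in\si}z^{n_i}\frac{\Gamma(c_i+n_i)}{\Gamma(c_i)}\,\one_\nu\qquad(\nu\in\Boxs,\ n_i\in\bZ),
\end{equation}
with $c_i$ as in \eqref{eqn:kappa}.

The series $\hat I(w_k)$ is a power series in $q$. It is homogeneous of degree $|k|$ if $\deg z=\deg\lambda=1$ and $\deg q^d=\sum d_j$. Its constant term is a polynomial in $z$ that is congruent to $\one_k$ modulo $z$.

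\begin{theorem}[Coates-Corti-Iritani-Tseng {\cite{CCIT1}, \cite[Theorem 4.28]{CCIT2}}]\label{thm:CCIT}
There is a mirror map $\btau\in p+H[[\bK]]$ with $\btau=p+O(q)$, such that $S(z)^{-1}I(w_k)$ lies in $H[z][[\bK]]$ for every $k\in N$.
\end{theorem}

From now on all potentials are evaluated at this $\btau$. By the divisor equation, $S=e^{-p/z}\hat S$ with $\hat S=1+O(q)$.

\subsection{Flat forms}
The constant terms of the $\hat I(w_{k^s})$ form a basis of $H[z]$, since their determinant has degree zero and equals $1$ at $z=0$. So there is a unique $\bC[\lambda,z]$-linear map $\Phi$ from $H[z]$ to the span of the $w_{k^s}$ such that
\[
\bI:=\hat I\circ\Phi=1+O(q).
\]
Solving order by order, we find a unique matrix $G=1+O(q)$ over $\bC[\lambda,z][[\bK]]$ with $\bI G=1+O(z^{-1})$. This is the Birkhoff factorization used in \cite{Ba,Ir07,CCIT2}. By uniqueness $G$ is homogeneous, and Theorem \ref{thm:CCIT} gives $\bI G=\hat S$.

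\begin{definition}\label{def:flat}
The \emph{flat form} of $\gamma\in H$ is $f_\gamma\Omega$, where $f_\gamma=\Phi(G\gamma)$. The \emph{primitive form} is $\zeta=f_{\one_0}\Omega$.
\end{definition}

Let $A_0$ be multiplication by $\delta p$. Its eigenvalues are rational linear forms in $\lambda$. Fix a finite set $M_0\subset M\setminus0$ containing the characters $\chi_s$ of Lemma \ref{lem:K}(a), the forms $|G_\si|\lambda_{\si,i}$, and an integer multiple of each non-zero difference of eigenvalues of $A_0$.

Fix a small $c_*>0$. Call $\lambda$ \emph{regular} if $|\lambda|\le\lmax+1$ and $|\langle\chi,\lambda\rangle|\ge c_*$ for all $\chi\in M_0$. Let $0<|z|\le1$ and $|\arg z|\le2\pi$. Call $(\lambda,z)$ \emph{good} if $\lambda$ is regular and each $\langle\chi,\lambda\rangle/z$, $\chi\in M_0$, has distance at least $c_*$ from $\bZ$.

Estimates at good points will be extended by the maximum principle. Fix a unit vector $\lambda_0\in N_\bC$ on which no $\chi\in M_0$ vanishes, and let $|\lambda|\le\lmax$. The points $\lambda+x\lambda_0$ with $|x|\le1$ that are not good lie in $O(1/|z|)$ discs of radius $O(c_*|z|)$ and $O(1)$ discs of radius $O(c_*)$. So if $c_*$ is small, some circle $|x|=\text{const}\in(\frac12,1)$ consists of good points. We call it a \emph{good circle} around $\lambda$.

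For a series $F$ in $q$ and an integer $d$, let $F_d$ be its part of order $d$, and let $F_{\le d}$ be its truncation. Let $\|F_d\|$ be the sum of the norms of the coefficients of $F_d$. The value of $F_d$ then satisfies $|F_d|\le\|F_d\|\,|q|^d$. Part (a) below is a quantitative form of the gauge fixing estimates of \cite{Ir07} and \cite[Theorem 7.2]{CCIT2}.

\begin{proposition}\label{prop:bounds}
Let $|\lambda|\le\lmax+1$ and $d\ge1$.
\begin{enumerate}
\item[(a)] We have $\|\btau_d\|\le C^d$, and $\|G_d\|\le C^d(1+d|z|)^{n+\beta d}$ for all $z$.
\item[(b)] For small $|q|$, the series $\hat S$ converges to a meromorphic function of $\lambda$ and $z\ne0$. At good points, $\|\hat S_d\|\le C^de^{C/|z|}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose $r_0\ge3$ with $r_0\ge2\|\mathrm{ad}A_0\|$. Write $\|F_d\|'$ for the maximum of $\|F_d\|$ on the disc $|z|\le r_0/d$.

\emph{Step 1.} Let $\chi$ run over a basis of $M$. For each $k\in N$ there is a relation
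\[
\one_k=\sum_sg_se_s+\sum_{\chi,\ |l|=|k|-1}g_{\chi,l}\langle\chi,\lambda\rangle\one_l
\]
with complex coefficients whose absolute values have sum at most $C$. This is clear for the finitely many $k$ with $|k|\le n+1$, and $g_s=0$ when $|k|>n$. Any other $\one_k$ equals $\one_{k'}\one_{k''}$ with $n<|k'|\le n+1$, and we multiply the relation for $k'$ by $\one_{k''}$.

The $w_k$ multiply like the $\one_k$ modulo $q$. By \eqref{eqn:relations}, modulo the kernel of $I$,
\[
w_k\equiv\sum_sg_sw_{k^s}+\sum_{\chi,l}g_{\chi,l}\langle\chi,\lambda+zl\rangle w_l+\sum_{d'\in\bK\setminus0,\ |l|\le|k|+C_2}g'_{d',l}\,q^{d'}w_l.
\]
Here $C_2$ and $\sum|g'_{d',l}|$ are bounded independently of $k$. Iterating expresses $I(w_k)$ through the $I(w_{k^s})$. When we compute the part of order $d$, each step lowers $|k|+(C_2+1)d$ by at least $1$. Each step costs a bounded factor as long as $|z|(|k|+d)$ is bounded. So for fixed $k$, this part is at most $C^d$ in the norm $\|\cdot\|'$.

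Together with \eqref{eqn:relations}, this gives
\[
-z\delta(e^{-p/z}\bI)=e^{-p/z}\bI A,
\]
where $A$ is a matrix over $\bC[\lambda,z][[\bK]]$ with constant term $A_0$ and $\|A_d\|'\le C^d$.

\emph{Step 2.} The matrix $B=(\delta\btau)\star_\btau$ is independent of $z$, and $-z\delta S=SB$. Hence $AG-z\delta G=GB$. In order $d$ this reads
\[
(\mathrm{ad}A_0-zd)G_d-B_d=F_d,\qquad F_d=-A_d+\sum_{0<d'<d}(G_{d'}B_{d-d'}-A_{d-d'}G_{d'}).
\]
Write $F_d=\sum_jz^jF_{d,j}$. Substituting the operator $\mathrm{ad}A_0/d$ for $z$ gives $B_d=-\sum_j(\mathrm{ad}A_0/d)^jF_{d,j}$. By Cauchy's inequality, $\|B_d\|\le2\|F_d\|'$. Inverting $\mathrm{ad}A_0-zd$ on $|z|=r_0/d$ then gives $\|G_d\|'\le2\|F_d\|'$.

The discs shrink as $d$ grows, so the numbers $t_d=\|F_d\|'$ satisfy
\[
t_d\le C^d+\sum_{0<d'<d}2t_{d'}(2t_{d-d'}+C^{d-d'}).
\]
The corresponding equality has a convergent generating function, by the implicit function theorem. So $\|B_d\|$ and $\|G_d\|'$ are at most $C^d$. Since $B\one_0=\delta\btau$, this bounds $\btau_d$. By homogeneity, $G_d$ has degree at most $n+\beta d$ in $(\lambda,z)$. This proves (a).

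\emph{Step 3.} We have
\begin{equation}\label{eqn:S}
(\mathrm{ad}A_0-zd)\hat S_d=\sum_{d'<d}\hat S_{d'}B_{d-d'}.
\end{equation}
For regular $\lambda$, the fixed point basis diagonalizes $A_0$ with bounded transition matrices. The inverse of $\mathrm{ad}A_0-zd$ is therefore at most $Cm_d/(d|z|)$. Here $m_d\ge1$ is the maximum of $d/|d-x|$ over the eigenvalues $x$ of $\mathrm{ad}A_0/z$.

At a good point, each non-zero $x$ is $O(1/|z|)$ and has distance at least $c$ from $\bZ$. The ratios $d/|d-x|$ with $d\ge2|x|$ are at most $2$. By Stirling's formula, any product of the other ratios is at most $e^{C/|z|}$. Hence $m_1\cdots m_d\le C^de^{C/|z|}$. By induction, $\|\hat S_d\|$ is at most $m_1\cdots m_d$ times the coefficient of $t^d$ in
\[
\exp\Big(\frac C{|z|}\sum_{d'\ge1}\|B_{d'}\|\frac{t^{d'}}{d'}\Big).
\]
This proves the bound in (b). On any compact set with $z\ne0$, only finitely many of the inverses in \eqref{eqn:S} have poles, and the others are $O(1/d)$. After clearing these poles, the same majorant proves convergence.
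\end{proof}

By (a), the coefficient of each power of $z$ in $G$ converges. So for small $q$, each $f_\gamma$ is a formal power series in $z$ whose coefficients are Laurent polynomials.

\begin{proposition}\label{prop:semi-positive}
In the semi-positive case, $\zeta=\Omega$ and each $f_\gamma$ is a polynomial in $(\lambda,z)$. Modulo expressions $f\,\partial_\chi\tW-z\partial_\chi f$, it is independent of $z$.
\end{proposition}
\begin{proof}
Polynomiality follows from Proposition \ref{prop:bounds}(a) and homogeneity. By \eqref{eqn:I}, the coefficient of $\one_0$ in $\hat I(f)$, at $\lambda=0$, is the constant term of the Laurent series $fe^{-W/z}$. Since $\deg q^d\ge0$, it follows that $\hat I(1)=\one_0+O(z^{-1})$. Hence $f_{\one_0}=1$.

Modulo the stated expressions, $\langle\chi,\lambda\rangle\equiv\partial_\chi W$, which has no constant term, and $z\langle\chi,k\rangle Y^k\equiv Y^k\partial_\chi\tW$. Induction on the degree in $z$ gives $f_\gamma\equiv f'+zQ(z)$, where $f'$ is independent of $z$, and $Q$ is a polynomial independent of $Y$ and $\lambda$. The series $\hat I(f_\gamma)=\hat S\gamma$ contains no positive power of $z$. So neither does the constant term of $(f'+zQ)e^{-W/z}$ at $\lambda=0$, and $Q=0$.
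\end{proof}

These expressions contribute exact forms, which affect neither the integrals nor the stationary phase expansions below. In the semi-positive case we use the representatives that are independent of $z$.

\subsection{Integrals over truncated branes}
Tameness is not used in this subsection. Let $s_0\ge1$ be an upper bound for the sums $\sum_is_{ij}$ in \eqref{eqn:chart}. Put $c_0=1/(8s_0)$ and $d_0=\lfloor c_0R/|z|\rfloor$.

\begin{proposition}\label{prop:estimate}
Let $R$ be admissible, let $(\lambda,z)$ be good, and put $\phi=\arg z$. Then $|Z(\cE,z)|\le e^{C\ell/|z|}$ and
\begin{equation}\label{eqn:estimate}
\Big|\int_{\Xi^R_\phi(\cE)}e^{-\tW/z}\,\Phi(G_{\le d_0}\gamma)\,\Omega-(Z(\cE,z),\gamma)\Big|\le e^{-(cR-C\ell)/|z|}.
\end{equation}
\end{proposition}
\begin{proof}
By Stirling's formula and the reflection formula, $|z^{c_i}\Gamma(c_i)|\le e^{C/|z|}$ at good points. Hence $|e^{-p/z}\kappa_z(\cE)|\le e^{C\ell/|z|}$, and Proposition \ref{prop:bounds}(b) gives the bound on $Z$.

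Call a quantity \emph{negligible} if it satisfies a bound of the form \eqref{eqn:estimate}. We first show that for $k=k^1,\dots,k^\mu$, the difference
\begin{equation}\label{eqn:monomial}
\int_{\Xi^R_\phi(\cE)}e^{-\tW/z}w_k\Omega-\big(\kappa_z(\cE),e^{-p/z}\hat I(w_k)_{\le d_0}\big)
\end{equation}
is negligible. It is an equivariant function of $\cE$, and $|1-e^{2\pi\ii\langle\chi_s,\lambda\rangle/z}|\ge c$. By Lemma \ref{lem:K}(a), we may take $\cE=\cO_{\fp_\si}\otimes\cL_l$. Then $v\in\si$ and $u$ is bounded on the cycle. Put $W_\si=\sum_{i\in\si}X_i$, so that
\[
e^{-\tW/z}=e^{-p|_\si/z}\,e^{-W_\si/z}\,e^{-U_\si/z}\prod_{i\in\si}X_i^{\lambda_{\si,i}/z}.
\]

\emph{Step 1: truncating the series.} Expand $w_ke^{-U_\si/z}$, and let $F$ be the sum of the terms of order at most $d_0$. A term containing $t$ factors from $U_\si$ has order between $t$ and $C_3(t+1)$, where $C_3$ does not depend on $\eta$. On $\Xi^R_\phi(\cE)$ we have $|X_j|\le\eta R$ for $j\notin\si$. The omitted terms are thus bounded by
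\[
|w_k|\sum_{t>d_0/C_3-1}\frac{(r\eta R/|z|)^t}{t!}\le|w_k|\exp\Big(1-\frac{d_0}{C_3}+\frac{3r\eta R}{|z|}\Big).
\]
By Lemma \ref{lem:brane}, $\Re(W_\si/z)\ge-C/|z|$. In the coordinates $(v,u)$, the form $e^{\langle y,\lambda\rangle/z}w_k\Omega$ is bounded by $e^{C(\ell+|v|)/|z|}$. If $6r\eta\le c_0/C_3$, the omitted terms therefore have negligible integral.

\emph{Step 2: completing the cycle.} For $|v|>\log R$, start from $\iota_\phi(v\log R/|v|,u)$ and add $|v|-\log R$ to each $x_i$ with $i\in\si$. This extends $\Xi^R_\phi(\cE)$ to a cycle $\mathcal C_\phi$. On the added part, with $\varrho=e^{|v|}$, we have $\Re(W_\si/z)\ge\varrho/(2|z|)$, and $|X_j|\le\eta R(\varrho/R)^{s_0}$ for $j\notin\si$. Hence
\[
|F|\le|w_k|\,e^{r\eta R/|z|}(\varrho/R)^{s_0d_0}\le|w_k|\,e^{\varrho/(4|z|)}.
\]
The bound on $e^{\langle y,\lambda\rangle/z}w_k\Omega$ still holds. So once $w_ke^{-U_\si/z}$ is replaced by $F$, the added part has negligible integral.

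\emph{Step 3: integrating monomials.} For all complex numbers $c'_i$ we claim that
\[
\int_{\mathcal C_\phi}e^{-W_\si/z}\prod_{i\in\si}X_i^{c'_i}\,\Omega=\frac1{|G_\si|}\prod_{i\in\si}z^{c_i'}\Gamma(c_i')e^{-2\pi\ii l_ic_i'}(1-e^{2\pi\ii c'_i}).
\]
First let $\phi=0$. Deform each $|X_i|$ linearly to $e^{v_i}$, keeping its argument. Then $W_\si$ varies linearly, so $\Re W_\si\ge\frac12e^{|v|/n}-C$ throughout, and Stokes' theorem applies. The deformation ends at the product of the contours \eqref{eqn:hankel}, on which $\Omega=|G_\si|^{-1}\prod dx_i$. The claim is then Hankel's formula. For general $\phi$, the integral is holomorphic in $z$ near the ray $\arg z=\phi$, and is locally independent of $\phi$ by Stokes' theorem. The claim follows by analytic continuation.

Apply this to each term of $F$, and compare with \eqref{eqn:kappa} and \eqref{eqn:local}. The result is the pairing in \eqref{eqn:monomial}, so \eqref{eqn:monomial} is negligible.

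\emph{Step 4: passing to flat forms.} Let $\epsilon_0$ be small. By Proposition \ref{prop:bounds} and admissibility, $|G_d|\le8^{-d}$ for $d\le d_0$, and $|\hat S_d|\le8^{-d}e^{C/|z|}$ for all $d$. In particular $G_{\le d_0}$ is bounded. So the integral in \eqref{eqn:estimate} differs negligibly from
\[
\big(\kappa_z(\cE),e^{-p/z}\,\bI_{\le d_0}G_{\le d_0}\gamma\big).
\]
We also have $|(G^{-1})_d|\le4^{-d}$ for $d\le d_0$, and $\bI=\hat SG^{-1}$. The part of order $d$ of $\bI_{\le d_0}G_{\le d_0}-\hat S$ is therefore at most $4^{-d}e^{C/|z|}$. It vanishes for $d\le d_0$, and \eqref{eqn:estimate} follows.
\end{proof}

Both $S$ and $\kappa_z$ have poles in $\lambda$, but these cancel in $Z$. For projective spaces, compare \cite{TV}.

\begin{proposition}\label{prop:holomorphic}
The function $Z(\cE,z)$ is holomorphic for $|\lambda|\le\lmax$, $0<|z|\le1$ and $|\arg z|\le2\pi$. Both bounds of Proposition \ref{prop:estimate} hold on this whole set.
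\end{proposition}
\begin{proof}
Fix $z$ and a good circle $\lambda+x\lambda_0$. Replace $a_j$ by $t^{h_j}a_j$ with $0<t\le1$, and for an integer $k\ge0$ consider
\[
Q(t)=\oint x^k\,(Z(\cE,z),\gamma)\,dx.
\]
For small $t$ the number $R=t^{-1/(\beta+1)}$ is admissible. The integral in \eqref{eqn:estimate} is entire in $\lambda$. Hence $Q(t)$ decays faster than every power of $t$.

On the other hand, by \eqref{eqn:S} the integrand has finitely many poles inside the circle, and their positions do not depend on $t$. By the residue theorem, $Q(t)$ is a finite sum of terms $t^\rho(\log t)^jF(t)$, with $\rho\in\bC$ and $F$ holomorphic on $|t|\le1$. A sum of this form that decays faster than every power is zero.

So $Q(1)=0$ for all $k$, and $Z$ has no poles inside the circle. It is therefore given by Cauchy's integral over the circle, which is holomorphic in $(\lambda,z)$. The bounds follow from the maximum principle.
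\end{proof}

\subsection{Borel summation}
We recall Watson's theorem \cite{So}. Let $F$ be holomorphic for small $|z|$ in the sector $|\arg z-\theta|<\frac\pi2+\varepsilon$. Suppose that for some constant $C'$ and all $J$,
\begin{equation}\label{eqn:gevrey}
\Big|F(z)-\sum_{j<J}F^{(j)}z^j\Big|\le(C')^{J+1}J!\,|z|^J.
\end{equation}
Then $\sum F^{(j)}z^j$ is Borel summable in the direction $\theta$, and its sum is $F$.

\begin{theorem}\label{thm:genus-zero}
Under Assumption \ref{ass:main}, let $|\lambda|\le\lmax$. Then $f_\gamma$ is Borel summable in the direction $\theta$. For all small $z>0$ and all $\cE$, its sum $f^\theta_\gamma$ satisfies
\begin{equation}\label{eqn:genus-zero}
(Z(\cE,z),\gamma)=\int_{\Xi(\cE)}e^{-\tW/z}f^\theta_\gamma\,\Omega.
\end{equation}
In the semi-positive case $f_\gamma^\theta=f_\gamma$, and this holds for all $z>0$.
\end{theorem}
\begin{proof}
In the semi-positive case every large $R$ is admissible. Letting $R\to\infty$ in \eqref{eqn:estimate} proves \eqref{eqn:genus-zero} for $0<z\le1$, and analytic continuation gives all $z>0$.

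Now let $\beta>0$, and keep $a$, $R$ and $\theta$ fixed. In this proof the symbol $O$ may hide a factor that depends on them. For $|\phi-\theta|\le3\varepsilon$ and $|\arg z-\phi|<\frac\pi2-2\varepsilon$, put
\[
P(\cE,\gamma)=\int_{\Xi_\phi(\cE)}e^{-\tW/z}\,\Phi(\gamma)\,\Omega.
\]
By \eqref{eqn:tail} the integral converges, and by Stokes' theorem it is independent of $\phi$. So $P$ is holomorphic on the sector $|\arg z-\theta|<\frac\pi2+\varepsilon$, and it is equivariant in $\cE$.

Let $|z|\le1$. By \eqref{eqn:tail} again, the tail contributes $O(e^{-(cR-C\ell)/|z|})$. Rotate the truncated brane from the angle $\phi$ to the angle $\arg z$. By Lemma \ref{lem:brane}, its boundary sweeps out a chain on which $\Re(W/z)\ge R\sin\varepsilon/(2|z|)$, so this changes the integral by a term of the same size. Proposition \ref{prop:holomorphic} now gives, on the whole sector,
\begin{equation}\label{eqn:wide}
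P(\cE,G_{\le d_0}\gamma)=(Z(\cE,z),\gamma)+O(e^{-(cR-C\ell)/|z|}).
\end{equation}

With the classes of Lemma \ref{lem:K}(b), define a matrix $\Theta$ by
\[
\Theta\gamma=(2\pi\ii z)^{-n}\sum_sP(\cF'_s,\gamma)\,Z(\cF_s,e^{\pi\ii}z).
\]
It is holomorphic on the sector by Proposition \ref{prop:holomorphic}. The unitarity of $S$ and Lemma \ref{lem:K} give
\begin{equation}\label{eqn:Theta}
(Z(\cE,z),\Theta\gamma)=\sum_s\chi_\bT(\cF_s,\cE)P(\cF_s',\gamma)=P(\cE,\gamma)\quad\text{for all }\cE.
\end{equation}
The same computation applies with $(Z(\,\cdot\,,z),\gamma)$ in place of $P(\,\cdot\,,\gamma)$. In that case the resulting matrix is the identity, because the $Z(\cE,z)$ span $H$ for generic $\lambda$ by \eqref{eqn:kappa}. Apply \eqref{eqn:wide} to the finitely many $\cF_s'$, and use the bound on $Z(\cF_s,e^{\pi\ii}z)$. If $C_0$ is large, we obtain $\Theta G_{\le d_0}=1+O(e^{-c/|z|})$. Thus $\Theta$ is invertible for small $|z|$, and
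\[
\Theta^{-1}=G_{\le d_0}+O(e^{-c/|z|}).
\]

It remains to check \eqref{eqn:gevrey}. Let $G_{d,j}$ be the coefficient of $z^j$ in $G_d$, and put $G^{(j)}=\sum_dG_{d,j}$. Proposition \ref{prop:bounds}(a) and Cauchy's inequality on $|z|=R/d$ give $|G_{d,j}|\le(2R)^n2^{-d}(d/R)^j$ for $d\ge1$. The difference $G_{\le d_0}-\sum_{j<J}G^{(j)}z^j$ consists of the terms with $d\le d_0$ and $j\ge J$, and those with $d>d_0$ and $j<J$. In both cases
\[
\Big(\frac{d|z|}R\Big)^j\le c_0^j\Big(\frac{d|z|}{c_0R}\Big)^J.
\]
Now $\sum_d2^{-d}d^J\le C^{J+1}J!$ and $e^{-c/|z|}\le J!(|z|/c)^J$. So $\Theta^{-1}$ satisfies \eqref{eqn:gevrey}, and it is the Borel sum of $G$. Hence $f^\theta_\gamma=\Phi(\Theta^{-1}\gamma)$, and \eqref{eqn:Theta} becomes \eqref{eqn:genus-zero}.
\end{proof}

Taking $\gamma=\one_0$ proves \eqref{eqn:main-zero}.

\begin{example}
Let $\cX$ be the Hirzebruch surface $\mathbb F_3$, with fibers $\mathcal D_1,\mathcal D_2$ and negative section $\mathcal D_3$. The class of $\mathcal D_3$ is $d=(1,1,-3,0)$. The coefficient of $q^d$ in $\hat I(1)$ is
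\[
\frac{\bar D_3(\bar D_3+z)(\bar D_3+2z)}{(\bar D_1-z)(\bar D_2-z)}=2\bar D_3+O(z^{-1}).
\]
If $\bar D_3$ is one of the $e_s$, then $\zeta=(1-2q^dX_3+\cdots)\Omega$.
\end{example}

\section{Topological recursion and Gromov-Witten potentials}\label{sec:recursion}

\subsection{Stationary phase and the $R$-matrix}
Let $\lambda$ be regular. For each $\si$, the function $\tW-U_\si$ has $|G_\si|$ non-degenerate critical points in $\cY$, given by $X_i=\lambda_{\si,i}$ for $i\in\si$. Denote all these points by $P^0_\alpha$, $1\le\alpha\le\mu$. For small $|q|$ they deform to non-degenerate critical points $P_\alpha$ of $\tW$. Define $\Asym_\alpha(f\Omega)\in\bC[[z]]$ by the stationary phase expansion along an oriented local thimble at $P_\alpha$:
\[
\int e^{-\tW/z}f\Omega\sim(2\pi z)^{n/2}e^{-\tW(P_\alpha)/z}\Asym_\alpha(f\Omega).
\]

Over formal power series in $q$, the quantum cohomology is semisimple. Let $\hat e_\alpha$ be the idempotents rescaled to length one, and let $u_\alpha$ be the canonical coordinates. We write $\mathrm B_k$ for the Bernoulli polynomials.

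\begin{theorem}[Givental \cite{Gi}, Teleman \cite{Te}, Zong \cite{Zo}]\label{thm:givental}
There is a series $\sR(z)=1+O(z)$ with $\sR(-z)^*\sR(z)=1$ and the following properties.
\begin{enumerate}
\item[(a)] The vectors $e^{u_\alpha/z}\sR(z)\hat e_\alpha$ are annihilated by all $z\partial_\gamma-\gamma\star_\btau$.
\item[(b)] At $q=0$, the operator $\sR(z)^{-1}$ multiplies $\gamma_{\si,\nu}$ by
\[
\exp\sum_{i\in\si}\sum_{k\ge1}\frac{(-1)^{k+1}\mathrm B_{k+1}(\nu_i)}{k(k+1)}\Big(\frac z{\lambda_{\si,i}}\Big)^k.
\]
\item[(c)] The ancestor invariants are obtained by Givental's action of $\sR$ on the topological field theory of $(H,\star_\btau)$.
\end{enumerate}
\end{theorem}

Put $r_\alpha(z)=\sR(-z)\hat e_\alpha$. The next identification goes back to Givental \cite{Gi}; see also \cite{CCIT2,Ir20}. We include a proof in our normalization.

\begin{proposition}\label{prop:R}
With suitable labels and signs of the $\hat e_\alpha$, we have $\Asym_\alpha(f_\gamma\Omega)=(r_\alpha(z),\gamma)$.
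\end{proposition}
\begin{proof}
The maps $\one_\nu\mapsto w_\nu(P_\alpha^0)$ are the characters of the Chen-Ruan ring at $\fp_\si$. At $q=0$ they label the $\hat e_\alpha$, with
\[
(\hat e_\alpha,\one_\nu)=|G_\si|^{-1}w_\nu(P^0_\alpha)\prod_{i\in\si}\lambda_{\si,i}^{-1/2}.
\]
Let $r^0_\alpha$ be the value of $r_\alpha$ at $q=0$. By Stirling's series for $\Gamma(\lambda_{\si,i}/z+\nu_i)$ and Theorem \ref{thm:givental}(b), the expansion of $w_\nu\Omega$ for the phase $\tW-U_\si$ is $(r_\alpha^0(z),\one_\nu)$.

Stationary phase expansions commute with Taylor expansion in parameters. They also permit integration by parts, which for the phase $\tW-U_\si$ is the rule \eqref{eqn:local}. So, as power series in $q$ over $\bC((z))$,
\[
e^{-u''/z}\Asym_\alpha(f_\gamma\Omega)=(r^0_\alpha,\hat I(f_\gamma))=(r_\alpha^0,\hat S\gamma),
\]
where $u''=O(q)$ is the change in the critical value.

By Theorem \ref{thm:givental}(a), the covector $e^{-u_\alpha/z}(r_\alpha,\cdot\,)$ satisfies the same differential equation as the rows of $S$. As in \eqref{eqn:S}, a solution is determined by its term of order zero. Therefore $e^{-u'/z}(r_\alpha,\gamma)=(r_\alpha^0,\hat S\gamma)$ for some $u'=O(q)$.

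Taking $\gamma=\one_0$ shows that $e^{(u'-u'')/z}$ contains no negative power of $z$. Hence $u'=u''$, and the proposition follows.
\end{proof}

\subsection{The recursion}
On the complement of the critical points, let $V$ be the vector field of type $(1,0)$ that is orthogonal to $\ker d\tW$ and has $V(\tW)=1$. Let $\omega$ be a smooth closed $n$-form with $d\tW\wedge\omega=0$, for instance a holomorphic $n$-form. Put
\[
\sD\omega=d\iota_V\omega.
\]
Since $\omega=d\tW\wedge\iota_V\omega$, the form $\sD\omega$ has the same two properties, and
\begin{equation}\label{eqn:parts}
e^{-\tW/z}\,\sD\omega=z^{-1}e^{-\tW/z}\omega+d(e^{-\tW/z}\iota_V\omega).
\end{equation}
To integrate $e^{-\tW/z}\sD^k(f\Omega)$, we push the cycle slightly off the critical points. By \eqref{eqn:parts} the result does not depend on how this is done, and
\[
\Asym_\alpha(\sD^k(f\Omega))=z^{-k}\Asym_\alpha(f\Omega).
\]

Let $\cV$ be the span of the forms $\sD^{k+1}(f_\gamma\Omega)$ with $k\ge0$. It plays the role of the space of normalized differentials of the second kind. Define the formal Laplace transform
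\[
\sL:\bC((t^2))dt\to\bC((z)),\qquad t^{2k}dt\mapsto(2k-1)!!\,z^k\quad(k\in\bZ),
\]
where $(-1)!!=1$ and $(-2k-1)!!=(-1)^k/(2k-1)!!$. The \emph{local expansion} of $\omega$ at $P_\alpha$ is $\omega(t)=\sL^{-1}\Asym_\alpha(\omega)$.

The vectors $r_\alpha(0)$ form a basis. By Proposition \ref{prop:R}, an element of $\cV$ is therefore determined by the polar parts of its local expansions, and these can be prescribed freely. Let $\xi_{\alpha,k}\in\cV$ have polar part $(2k+1)t^{-2k-2}dt$ at $P_\alpha$ and none at the other points. Let $\xi^+_{\alpha,k}(t)$ be its regular part at $P_\alpha$. At $P_\alpha$ we set
\begin{gather*}
\omega_{0,1}(t)=\sL^{-1}\big(z\Asym_\alpha(\zeta)\big),\qquad\omega_{0,2}(y,t)=\omega_{0,2}(t,y)=\sum_{k\ge0}\xi_{\alpha,k}(y)\,t^{2k}dt,\\
\omega_{0,2}(t,t)=\frac{dt^2}{4t^2}+\sum_{k\ge0}\xi^+_{\alpha,k}(t)\,t^{2k}dt.
\end{gather*}

\begin{definition}\label{def:recursion}
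For $2g-2+m>0$ and $J=\{2,\dots,m\}$, define $\omega_{g,m}\in\cV^{\otimes m}$ by
\begin{multline*}
\omega_{g,m}(y_1,y_J)=-\sum_\alpha\Res_{t=0}\frac{\int_0^t\omega_{0,2}(y_1,\cdot\,)}{2\,\omega_{0,1}(t)}\Big(\omega_{g-1,m+1}(t,t,y_J)\\
+\sum_{\substack{g_1+g_2=g\\J_1\sqcup J_2=J}}\omega_{g_1,|J_1|+1}(t,y_{J_1})\,\omega_{g_2,|J_2|+1}(t,y_{J_2})\Big).
\end{multline*}
An argument $t$ means the local expansion at $P_\alpha$. Terms containing $\omega_{0,1}$ are omitted from the inner sum.
\end{definition}

We compare this with the Eynard-Orantin recursion on $\mu$ formal discs, with involution $t\mapsto-t$ and kernel $\frac12\int_{-t}^t\mathcal B/(\omega_{0,1}(t)-\omega_{0,1}(-t))$. Combined with Theorem \ref{thm:givental}(c), the main result of \cite{DOSS} takes the following form.

\begin{theorem}[Dunin-Barkowski, Orantin, Shadrin and Spitz]\label{thm:DOSS}
On the disc $\alpha$, let $\sL\omega_{0,1}=z(r_\alpha(z),\one_0)$. On the pair of discs $(\alpha,\alpha')$, let
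\[
\mathcal B(t,t')=\delta_{\alpha\alpha'}\frac{dt\,dt'}{(t-t')^2}+(\sL\otimes\sL)^{-1}\frac{\delta_{\alpha\alpha'}-(r_\alpha(z),r_{\alpha'}(z'))}{z+z'}.
\]
For $2g-2+m>0$, the Eynard-Orantin invariant of type $(g,m)$ on the discs $\alpha_1,\dots,\alpha_m$ is
\[
(\sL^{\otimes m})^{-1}\llangle\frac{r_{\alpha_1}(z_1)}{z_1+\bar\psi_1},\dots,\frac{r_{\alpha_m}(z_m)}{z_m+\bar\psi_m}\rrangle^\cX_{g,m}.
\]
\end{theorem}

\begin{proposition}\label{prop:omega}
For regular $\lambda$ and $|q|\le\epsilon_0$,
\begin{equation}\label{eqn:omega}
\omega_{g,m}=\sum_{s_i,k_i}\llangle e_{s_1}\bar\psi_1^{k_1},\dots,e_{s_m}\bar\psi_m^{k_m}\rrangle^\cX_{g,m}\bigotimes_{i=1}^m(-1)^{k_i}\sD^{k_i+1}(f_{e^{s_i}}\Omega).
\end{equation}
The coefficients in this finite sum converge, and are holomorphic, for all $|\lambda|\le\lmax$.
\end{proposition}
\begin{proof}
Expand $\mathcal B$ for $|t|<|t'|$, and keep the terms $t^{2k}dt$. The Laplace transform of the result is
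\[
-\frac{(r_\alpha(z),r_{\alpha'}(z'))}{z+z'},
\]
expanded in powers of $z$. By Proposition \ref{prop:R}, the coefficient of $z^k$ is $\Asym_{\alpha'}$ of an element of $\cV$ that does not depend on $\alpha'$. Comparing polar parts, we see that the coefficient of $t^{2k}dt$ in $\mathcal B$ is the local expansion of $\xi_{\alpha,k}$. In particular $\mathcal B(t,-t)=-\omega_{0,2}(t,t)$.

The terms $t^{2k+1}dt$ of $\mathcal B(t,t')$ do not contribute to the recursion. They drop out of the kernel and cancel in pairs in the quadratic sum. The only exception is $(g,m)=(0,3)$, where a product of two of them vanishes to second order and gives no residue. All the other terms change sign under $t\mapsto-t$.

So the local expansions of the $\omega_{g,m}$ satisfy the recursion of Theorem \ref{thm:DOSS}. Both sides of \eqref{eqn:omega} thus have the same local expansions, and they agree as series in $q$.

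Now replace $q^d$ by $x^{|d|}q^d$. For regular $\lambda$, the input of the recursion is holomorphic on $|x|\le2$, and the leading coefficient of $\omega_{0,1}$ does not vanish there. So the coefficients of $\omega_{g,m}$ are holomorphic on this disc, and the ancestor series converge uniformly for regular $\lambda$. Since $\cX$ is proper, their terms are polynomials in $\lambda$. The maximum principle on good circles gives uniform convergence for $|\lambda|\le\lmax$.
\end{proof}

Thus the output of the recursion extends holomorphically in $\lambda$. This defines $\omega_{g,m}$ for all $|\lambda|\le\lmax$, even where the critical points degenerate. Its Borel sum is obtained by replacing $f_\gamma$ in the $i$-th factor by $f^\theta_\gamma(z_i)$.

\subsection{Proof of the main theorem}
Equation \eqref{eqn:main-zero} and the summability were proved in Theorem \ref{thm:genus-zero}. By tameness, the forms $\sD^k(f^\theta_\gamma\Omega)$ and their contractions with $V$ grow at most polynomially in $|W|$ along $\Xi(\cE)$. So \eqref{eqn:parts}, Stokes' theorem and Theorem \ref{thm:genus-zero} give
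\[
\int_{\Xi(\cE)}e^{-\tW/z}\,\sD^{k+1}(f^\theta_\gamma\Omega)=z^{-k-1}(Z(\cE,z),\gamma).
\]
By \eqref{eqn:omega}, the right side of \eqref{eqn:main} is therefore
\[
\llangle\frac{Z(\cE_1,z_1)}{z_1+\bar\psi_1},\dots,\frac{Z(\cE_m,z_m)}{z_m+\bar\psi_m}\rrangle^\cX_{g,m}.
\]
By \eqref{eqn:ancestor}, this is the left side of \eqref{eqn:main}. That series, summed by order in $q$, converges away from the poles of its terms by Propositions \ref{prop:bounds} and \ref{prop:omega}. Its sum extends holomorphically across these poles by Proposition \ref{prop:holomorphic}. The assertions in the semi-positive case follow from Proposition \ref{prop:semi-positive} and Theorem \ref{thm:genus-zero}. \qed

\begin{example}
Let $\cX=\bP^n$, with the basis $\bar D_1\cdots\bar D_k$, $0\le k\le n$. By \eqref{eqn:I}, $\hat I(X_1\cdots X_k)=\bar D_1\cdots\bar D_k+O(z^{-1})$. So $G=1$, and the flat forms are $X_1\cdots X_k\,\Omega$. For $n=1$ we have $\sD\omega=d(\omega/d\tW)$, and the elements of $\cV$ are rational differentials with poles only at the two critical points. The $\omega_{g,m}$ are then the usual Eynard-Orantin invariants, and up to sign conventions \eqref{eqn:main} is the descendant formula of \cite{FLZ}.
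\end{example}

\begin{thebibliography}{99}

\bibitem{Ab} M. Abouzaid, \emph{Morse homology, tropical geometry, and homological mirror symmetry for toric varieties}, Selecta Math. 15 (2009).

\bibitem{AFW} K. Aleshkin, B. Fang and J. Wang, \emph{Mirror symmetric Gamma conjecture for toric GIT quotients via Fourier transform}, arXiv:2501.14222.

\bibitem{Ba} S. Barannikov, \emph{Semi-infinite Hodge structures and mirror symmetry for projective spaces}, arXiv:math/0010157.

\bibitem{BCS} L. Borisov, L. Chen and G. Smith, \emph{The orbifold Chow ring of toric Deligne-Mumford stacks}, J. Amer. Math. Soc. 18 (2005).

\bibitem{CCIT1} T. Coates, A. Corti, H. Iritani and H.-H. Tseng, \emph{A mirror theorem for toric stacks}, Compos. Math. 151 (2015).

\bibitem{CCIT2} T. Coates, A. Corti, H. Iritani and H.-H. Tseng, \emph{Hodge-theoretic mirror symmetry for toric stacks}, J. Differential Geom. 114 (2020), arXiv:1606.07254.

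\bibitem{CIJ} T. Coates, H. Iritani and Y. Jiang, \emph{The crepant transformation conjecture for toric complete intersections}, Adv. Math. 329 (2018).

\bibitem{DOSS} P. Dunin-Barkowski, N. Orantin, S. Shadrin and L. Spitz, \emph{Identification of the Givental formula with the spectral curve topological recursion procedure}, Comm. Math. Phys. 328 (2014).

\bibitem{EO} B. Eynard and N. Orantin, \emph{Invariants of algebraic curves and topological expansion}, Commun. Number Theory Phys. 1 (2007).

\bibitem{Fa} B. Fang, \emph{Central charges of T-dual branes for toric varieties}, Trans. Amer. Math. Soc. 373 (2020), arXiv:1611.05153.

\bibitem{FLTZ1} B. Fang, C.-C. M. Liu, D. Treumann and E. Zaslow, \emph{T-duality and homological mirror symmetry for toric varieties}, Adv. Math. 229 (2012).

\bibitem{FLTZ2} B. Fang, C.-C. M. Liu, D. Treumann and E. Zaslow, \emph{The coherent-constructible correspondence for toric Deligne-Mumford stacks}, Int. Math. Res. Not. (2014), arXiv:0911.4711.

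\bibitem{FLYZ} B. Fang, C.-C. M. Liu, S. Yu and Z. Zong, \emph{Remodeling conjecture with descendants}, arXiv:2504.15696.

\bibitem{FLZ} B. Fang, C.-C. M. Liu and Z. Zong, \emph{The Eynard-Orantin recursion and equivariant mirror symmetry for the projective line}, Geom. Topol. 21 (2017).

\bibitem{FZ} B. Fang and P. Zhou, \emph{Gamma II for toric varieties from integrals on T-dual branes and homological mirror symmetry}, arXiv:1903.05300.

\bibitem{Gi} A. Givental, \emph{Gromov-Witten invariants and quantization of quadratic Hamiltonians}, Mosc. Math. J. 1 (2001).

\bibitem{Ha} A. Hanlon, \emph{Monodromy of monomially admissible Fukaya-Seidel categories mirror to toric varieties}, Adv. Math. 350 (2019).

\bibitem{Ir07} H. Iritani, \emph{Convergence of quantum cohomology by quantum Lefschetz}, J. Reine Angew. Math. 610 (2007).

\bibitem{Ir09} H. Iritani, \emph{An integral structure in quantum cohomology and mirror symmetry for toric orbifolds}, Adv. Math. 222 (2009).

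\bibitem{Ir20} H. Iritani, \emph{Global mirrors and discrepant transformations for toric Deligne-Mumford stacks}, SIGMA 16 (2020), 032.

\bibitem{KOS} K. Kurdyka, P. Orro and S. Simon, \emph{Semialgebraic Sard theorem for generalized critical values}, J. Differential Geom. 56 (2000).

\bibitem{La} Z. Lan, \emph{Equivariant mirror symmetry for footballs}, arXiv:2511.11661.

\bibitem{Mi} T. Milanov, \emph{The Eynard-Orantin recursion for the total ancestor potential}, Duke Math. J. 163 (2014).

\bibitem{So} A. Sokal, \emph{An improvement of Watson's theorem on Borel summability}, J. Math. Phys. 21 (1980).

\bibitem{Ta} D. Tang, \emph{Equivariant mirror symmetry for the weighted projective line}, arXiv:1712.04836.

\bibitem{TV} V. Tarasov and A. Varchenko, \emph{Equivariant quantum differential equation, Stokes bases, and K-theory for a projective space}, Eur. J. Math. 7 (2021).

\bibitem{Te} C. Teleman, \emph{The structure of 2D semi-simple field theories}, Invent. Math. 188 (2012).

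\bibitem{Yo} Y. Yomdin, \emph{The geometry of critical and near-critical values of differentiable mappings}, Math. Ann. 264 (1983).

\bibitem{Zo} Z. Zong, \emph{Equivariant Gromov-Witten theory of GKM orbifolds}, arXiv:1604.07270.

\end{thebibliography}
\end{document}
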